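# Stable List Decoding of Real and Complex Reed–Solomon Codes up to the Johnson Radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** An unknown polynomial of degree at most $d$ is sampled at $n$ points. Of these samples, $t$ carry small errors and the others are chosen by an adversary. Without the small errors, the Guruswami–Sudan algorithm lists all solutions whenever $t>\sqrt{nd}$. With them, the known guarantees require randomly placed outliers, an NP oracle, or exhaustive search. We give a deterministic polynomial-time decoder for the whole range $t>\sqrt{nd}$. It needs no knowledge of the noise level, its list obeys the Johnson bound, and its error is linear in the noise. For equally spaced points, a fixed ratio $t/n<1$ and a fixed gap to the Johnson radius, the noise is amplified by $2^{O(d)}$. This is optimal up to the constant in the exponent. The decoder replaces bivariate factorization by linearized least-squares steps on discs of doubling radius. As an application, we obtain a noise-tolerant worst-case to average-case reduction for Gaussian permanents at inverse-polynomial success probability.

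## I. Introduction

This paper concerns the decoding of Reed–Solomon codes over $\mathbb R$ and $\mathbb C$ when no sample is exact. Given pairs $(x_i,y_i)$, $1\le i\le n$, we seek the polynomials $p$ of degree at most $d$ such that

$$|p(x_i)-y_i|\le\delta\quad\text{for at least } t \text{ indices } i. \tag{1}$$

The remaining values are outliers, with arbitrary positions and sizes. The problem arises in impulse noise cancellation [1], in curve fitting [2], and in hardness proofs for quantum sampling [3], [4].

For $\delta=0$, the Berlekamp–Welch algorithm [5] applies when $t>(n+d)/2$. Sudan [6] went beyond unique decoding, and Guruswami and Sudan [7] reached the Johnson radius $t>\sqrt{nd}$. These methods rely on exact division or factorization, which an arbitrarily small perturbation can destroy. Numerical variants have been studied [8], [9]. The closest to ours is [9], which refines the Guruswami–Sudan roots by Newton's method and evaluates the result experimentally.

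Arora and Khot [2] posed the list decoding problem for $\delta>0$. They analyzed an exponential-time algorithm and showed that (1) can have $\exp(d^{1/2-o(1)})$ mutually distant solutions. A short list must therefore be allowed an error much larger than $\delta$. Later polynomial-time results assume that the outliers are a randomly placed minority [10], [11]. In that model, Kane, Karmalkar and Price [11] attain error close to $2\delta$.

For arbitrarily placed outliers, the lack of a noise-tolerant Berlekamp–Welch algorithm was an obstacle in the work of Aaronson and Arkhipov [3]. Bouland, Fefferman, Landau and Liu [4] proved a robust version for a minority of outliers, but their decoder uses an NP oracle; see also [12]. To our knowledge, no polynomial-time decoder with a proved noise guarantee was known for a constant fraction of adversarial outliers, even in the unique decoding range. Table I summarizes these results.

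**Table I.** Decoders for problem (1). The last row refers to equally spaced nodes, fixed $t/n$, and a fixed gap to the Johnson radius.

| | Outlier positions | Agreement | Error$/\delta$ | Time |
|---|---|---|---|---|
| Guruswami–Sudan [7] | arbitrary | $t>\sqrt{nd}$ | only $\delta=0$ | polynomial |
| Kane et al. [11] | random | majority | close to $2$ | polynomial |
| Bouland et al. [4] | arbitrary | majority | $2^{O(d)}$ | $\mathrm P^{\mathrm{NP}}$ |
| This paper | arbitrary | $t>\sqrt{nd}$ | $2^{O(d)}$ | polynomial |

We make two contributions. The first is a polynomial-time decoder for (1) in the entire Johnson range, for arbitrary nodes and every noise level. The second is the correct order, $2^{\Theta(d)}$, of the noise amplification in the setting of Table I.

The interpolation step is that of [7]. Newton lifting of its roots appears in [13], and differentiating to turn a cluster of roots into a simple root is a classical device [14]. Our analysis adds two ingredients. An inequality locates $p$ near a cluster of roots at a distance *linear* in $\delta$. A continuation over growing discs then finds the cluster without accumulating error.

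### A. Formulation and Assumptions

For a polynomial $p$, let $\rho(p)$ be the $t$-th smallest of the residuals $|p(x_i)-y_i|$. Thus (1) says that $\rho(p)\le\delta$. Let $\|f\|$ be the sum of the moduli of the coefficients of $f$. This norm is submultiplicative and bounds $|f|$ on the unit disc.

A finite list $\mathcal L$ is called *$\Lambda$-stable* if

$$\min_{q\in\mathcal L}\|p-q\|\le\Lambda\,\rho(p)\quad\text{for every } p\in\mathbb C[x] \text{ with } \deg p\le d. \tag{2}$$

One such list serves all noise levels at once. In particular, it contains every exact solution. We make two assumptions.

**A1.** *The nodes $x_i$ are distinct and satisfy $|x_i|\le1$. All $x_i$ and $y_i$ have rational real and imaginary parts.*

**A2.** *The integers $d\ge1$ and $t\le n$ satisfy $t>\sqrt{nd}$.*

Running time means bit complexity. The geometry of the nodes and the gap in A2 enter through

$$\Phi=\max_i\prod_{k\ne i}\max\{1,|x_i-x_k|^{-1}\},\qquad m=\Big\lceil\frac{t^2}{t^2-nd}\Big\rceil .$$

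Note that $t>d$ and $2\le m\le n^2$.

### B. Notations and Paper Organization

We write $f^{[a]}=f^{(a)}/a!$ and $Q_j=\partial_y^jQ/j!$. For a center $z$ and a radius $h>0$, put

$$\|f\|_{z,h}=\sum_a|f^{[a]}(z)|\,h^a,\qquad |f|_{z,h}=\Big(\sum_a|f^{[a]}(z)|^2h^{2a}\Big)^{1/2}.$$

The set $A(p)$ consists of the $t$ indices with the smallest residuals, with ties broken by index. We use the parameters

$$D=mt-1,\qquad \ell=\lfloor D/d\rfloor,\qquad Y=\max\{1,|y_1|,\dots,|y_n|\},$$

$$\kappa=(d+1)2^d\Phi,\qquad H=2^{6mt}\Phi^{2m},\qquad K=2^{11D},\qquad \Lambda_0=2^{D+2}HK^{2\ell}.$$

They satisfy $D\ge3$, $d<D$ and $1\le\ell\le D$. Let $M$ be a common denominator of the data, and let $\nu=(2M)^{-d^2-d-1}$. The working precision $\varepsilon=2^{-B}$ is chosen so that

$$2^{2d+3}\kappa\Lambda_0Y\varepsilon<\nu . \tag{3}$$

A suitable integer $B$, polynomial in the input length, is easy to compute.

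Section II describes the decoder, states its guarantees, and gives the application to permanents. Section III contains the proofs, and Section IV lists open questions.

## II. Algorithms

The decoder has two phases. The initialization computes a polynomial $Q(x,y)$ that vanishes on the data, together with polynomially many starting points. The main algorithm grows each starting point into a candidate and then removes near-duplicates.

### A. Main Algorithm

Without noise, a solution $p$ satisfies $Q(x,p(x))=0$. With noise, $Q$ may be irreducible, and several of its roots may lie close to $p$. If $j$ of them do, then $p$ is close to a well-isolated root of $Q_{j-1}$. We therefore try every $j$.

Newton's method needs a starting guess that is good in all $d+1$ coefficients, which is not available. On a tiny disc, however, $p$ is almost constant. We start there and alternate between a linearized least-squares step and a doubling of the radius. Doubling increases the error by at most $2^d$, and the least-squares step gains this factor back.

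Three elementary operations are used.

- $\mathrm{Round}(q)$ rounds the real and imaginary parts of the Taylor coefficients of $q$ at $z$ to the nearest multiples of $\varepsilon^2$.
- $\mathrm{Snap}(q)$ is the polynomial of degree at most $d$ through the $d+1$ data points at which $q$ has the smallest residuals.
- $\mathrm{Prune}_w(\mathcal C)$ scans $\mathcal C$ in order of nondecreasing $\rho$. It keeps $q$ if $|A(q)\cap A(q')|\le w$ for every $q'$ kept earlier.

**Algorithm 1** (Newton continuation on expanding discs)

1. Obtain $Q$ and $\mathcal S$ from Algorithm 2. Set $\mathcal C=\{\mathrm{Snap}(0)\}$.
2. For each start $(j,z,v)\in\mathcal S$, set $q=v$. For $h=\varepsilon^2,2\varepsilon^2,4\varepsilon^2,\dots,1$, do the following.
   - Compute $F=Q_{j-1}(x,q(x))$ and $G=jQ_j(x,q(x))$. Abandon the start if $G=0$.
   - Find the polynomial $u$ of degree at most $d$ that minimizes $|F-Gu|_{z,h}$.
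   - Set $q=\mathrm{Round}(q-u)$. Abandon the start if some $|q^{[a]}(z)|$ exceeds $\varepsilon^{-2d-2}$.
3. For each start that was not abandoned, add $\mathrm{Snap}(q)$ to $\mathcal C$.
4. Output $\mathrm{Prune}_d(\mathcal C)$.

### B. Initialization

The interpolation is applied to the noisy data exactly as they are given.

**Algorithm 2** (Initialization)

1. Find a nonzero $Q(x,y)$, spanned by the monomials $x^ay^b$ with $a+db\le D$, that vanishes with multiplicity at least $m$ at every $(x_i,y_i)$.
2. For each $j\in\{1,\dots,\ell\}$ and $z\in\{0,1/D,\dots,1\}$ such that $Q_{j-1}(z,\cdot)$ is nonconstant, approximate each of its roots by a number $v$ to within $\varepsilon^2$.
3. Output $Q$ and the set $\mathcal S$ of all these triples $(j,z,v)$.

Step 1 has $nm(m+1)/2$ homogeneous linear equations. The number of unknowns is

$$\sum_{b\ge0}\max\{0,\,mt-db\}\ge \frac{m^2t^2}{2d}.$$

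This is larger, because $m(t^2-nd)\ge t^2>nd$. Hence $Q$ exists.

For Step 2 we use a standard fact [15]: all roots of a nonconstant polynomial over $\mathbb Q(\sqrt{-1})$ can be approximated to within $2^{-b}$ deterministically, in time polynomial in $b$ and the length of the polynomial.

### C. Recovery Guarantee

Fix $p$ of degree at most $d$, and expand

$$Q(x,p(x)+\zeta)=\sum_{i=0}^{\ell}g_i(x)\zeta^i,\qquad c_i=\|g_i\|. \tag{4}$$

Here $\deg g_i\le D-id$. We call $(j,z,s)$ *regular for $p$* if $j\ge1$, $|z|\le1$, $\varepsilon\le s\le1/\varepsilon$, and

$$|g_j(z)|\ge2^{-4D}c_j>0,\qquad c_is^i\le K^{-|i-j|}c_js^j\quad\text{for all } i. \tag{5}$$

The first theorem describes the continuation from a good start.

**Theorem 1 (Local Convergence).** *Let $\|p\|\le2\kappa Y$, let $(j,z,s)$ be regular for $p$, and let $\|v-p\|_{z,\varepsilon^2}\le s$. Then Algorithm 1 does not abandon the start $(j,z,v)$, and its last iterate satisfies $\|q-p\|\le s$.*

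The second shows that a good start is always present.

**Theorem 2 (Sufficient Initialization).** *Assume A1 and A2, and let $\rho(p)\le Y$. Then the hypotheses of Theorem 1 hold for some $(j,z,v)\in\mathcal S$ and some $s\le\Lambda_0\max\{\rho(p),\varepsilon\}$.*

Together they give the main result.

**Theorem 3 (Stable List Decoding).** *Under A1 and A2, Algorithm 1 runs in deterministic polynomial time. Its output is $\Lambda$-stable with*

$$\log\Lambda=O\big(m^2t^2/d+m\log\Phi\big),$$

*and it has at most $n(t-d)/(t^2-nd)$ elements. If $t>(n+d)/2$, the output is a single polynomial.*

For equally spaced nodes the bound can be expressed through $d$, $m$ and the agreement fraction alone.

**Theorem 4 (Equally Spaced Nodes).** *Assume A1 and A2, let $x_i=-1+2(i-1)/(n-1)$, and put $\alpha=t/n$.*

1. *A $\Lambda$-stable list with at most $m/\alpha$ elements and $\Lambda=\exp(O(m^2d/\alpha^2))$ can be computed in deterministic polynomial time.*
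2. *For the data $y_1=\dots=y_n=0$, no finite list is $\Lambda$-stable with $\Lambda<\alpha^{-d}$. If (2) is required only in the weaker form $\min_q\|p-q\|\le\Lambda\delta$ for all $p$ with $\rho(p)\le\delta$, where $\delta>0$ is known, then a list of $L$ elements still needs $\Lambda\ge\alpha^{-d}/L$.*

**Remark 1:** If $t^2\ge(1+\gamma)nd$, then $m\le2+1/\gamma$. For fixed $\gamma>0$ and fixed $\alpha<1$, the best amplification is therefore $2^{\Theta(d)}$, and it is attained in polynomial time. The dependence on $\alpha$ in the two bounds does not match.

**Remark 2:** Suppose that $\alpha\ge1/2+\eta$ and $\eta n\ge d$ in Theorem 4. Then $m=2$, and any two sets $A(q)$ share at least $2\eta n$ indices. Applying $\mathrm{Prune}_{\lfloor\eta n\rfloor}$ leaves one polynomial. By Lemma 8 below, it lies within $(C/\eta)^d\rho(p)$ of every $p$, where $C$ is an absolute constant. This is a robust Berlekamp–Welch decoder that needs no NP oracle.

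### D. Extension to Average-Case Hardness

Let $X$ be an $N\times N$ matrix with independent standard complex Gaussian entries. We consider oracles that read polynomially many bits of each entry and return a rational number of polynomial length.

**Theorem 5 (Gaussian Permanents).** *There is an absolute constant $C$ with the following property. Suppose that, with probability at least $\beta$, an oracle returns $|\mathrm{Per}\,X|^2$ to within*

$$\delta=\exp\big(-CN(\beta^{-2}+\log N)\big).$$

*Then a randomized algorithm using this oracle, running in time $\mathrm{poly}(N,1/\beta)$, maps every $W\in\{0,1\}^{N\times N}$ to a list of $O(\beta^{-2})$ integers that contains $(\mathrm{Per}\,W)^2$ with probability at least $2/3$.*

Cai and Hemachandra [16] showed that polynomial-size lists of candidate values suffice to compute #P functions exactly. The noise-tolerant reductions of [3], [4], [12] need either a success probability close to one, or a majority of correct answers together with an NP oracle. Theorem 5 needs neither. It does not improve the tolerance $\delta$, for which sharper results are known [17].

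## III. Proofs

### A. Definitions and Auxiliary Lemmas

**Lemma 6.** *Let $|z|\le1$, $0<h\le1$ and $\deg f\le k$.*

1. *We have $|f(z)|\le\|f\|_{z,h}\le2^k\|f\|$, $\ \|f\|\le2^k\|f\|_{z,1}$, and $\|f\|_{z,2h}\le2^k\|f\|_{z,h}$.*
2. *We have $\|fg\|_{z,h}\le\|f\|_{z,h}\|g\|_{z,h}\le2^{\deg f+\deg g}\|fg\|_{z,h}$.*

*Proof.* Part 1 follows from the binomial theorem. For part 2, an affine change of variable reduces the claim to the norm $\|\cdot\|$, for which the first inequality is clear. The Mahler measure $\mathsf M$ is multiplicative and satisfies $\mathsf M(f)\le\|f\|\le2^{\deg f}\mathsf M(f)$ [18]. This gives the second inequality. ∎

**Lemma 7.**

1. *If $\deg f\le d$ and $|f|\le\eta$ at $d+1$ nodes, then $\|f\|\le\kappa\eta$.*
2. *If $\deg f\le k$ and $|f|\le\eta$ at $k+1$ points of $[-1,1]$ with gaps at least $\sigma$, then $\|f\|\le(4e/(\sigma k))^k\eta$.*
3. *If $\deg f<mt$ and $|f^{[a]}(x_i)|\le\eta$ for all $a<m$ and all $i$ in a set $I$ of $t$ indices, then $\|f\|\le H\eta$.*

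*Proof.* In part 1, each Lagrange basis polynomial has norm at most $2^d\Phi$. In part 2, the norms of the basis polynomials sum to at most

$$\sum_{i=0}^k\frac{2^k}{\sigma^k\,i!\,(k-i)!}=\frac{(4/\sigma)^k}{k!}\le\Big(\frac{4e}{\sigma k}\Big)^k.$$

For part 3, put $\omega(x)=\prod_{i\in I}(x-x_i)$ and $r=1/(2t\Phi)$. Distinct nodes are at least $1/\Phi=2tr$ apart. On the circle $|\zeta-x_i|=r$ we therefore have

$$|\omega(\zeta)|\ge r\Big(1-\frac1{2t}\Big)^{t-1}\Phi^{-1}\ge\frac1{4t\Phi^2}.$$

Let $T_i$ be the Taylor polynomial of $f$ at $x_i$ of degree less than $m$. On the same circle, $|T_i|\le2\eta$. The proper rational function $f/\omega^m$ is the sum of its principal parts. Hence, for $|x|=2$,

$$\frac{f(x)}{\omega(x)^m}=\sum_{i\in I}\frac1{2\pi\sqrt{-1}}\oint_{|\zeta-x_i|=r}\frac{T_i(\zeta)\,d\zeta}{\omega(\zeta)^m(x-\zeta)} .$$

Here $|x-\zeta|\ge1/2$, $tr\le1/2$ and $|\omega(x)|\le3^t$. It follows that $|f(x)|\le2\cdot3^{mt}(4t\Phi^2)^m\eta$. By Cauchy's estimates, $\|f\|$ is at most twice this bound, which is at most $H\eta$. ∎

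**Lemma 8.** *Let all polynomials below have degree at most $d$, and let $w\ge d$.*

1. *We have $|\rho(p)-\rho(q)|\le\|p-q\|$ and $\|\mathrm{Snap}(q)-q\|\le\kappa\rho(q)$.*
2. *If $\mathrm{Snap}(p)\ne\mathrm{Snap}(q)$, then $\|\mathrm{Snap}(p)-\mathrm{Snap}(q)\|\ge\nu$.*
3. *Every $q\in\mathcal C$ is within $2\kappa\rho(q)$ of an element of $\mathrm{Prune}_w(\mathcal C)$. For the nodes of Theorem 4, $\kappa$ may be replaced by $(4en/w)^d$.*
4. *If $t^2>nw$, then $|\mathrm{Prune}_w(\mathcal C)|\le n(t-w)/(t^2-nw)$.*

*Proof.* Each residual changes by at most $\|p-q\|$ when $p$ is replaced by $q$. Together with Lemma 7(1), this gives part 1.

For part 2, write an interpolant as $f(Mx)/M$, where $f$ interpolates Gaussian integer data. By Cramer's rule, the coefficients of $f$ are Gaussian integers divided by a Vandermonde determinant. This determinant is a nonzero Gaussian integer of modulus at most $(2M)^{d(d+1)/2}$. A nonzero coefficient of the difference of two interpolants thus has modulus at least $\nu$.

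For part 3, suppose that $q$ is discarded because of $q'$. Then $\rho(q')\le\rho(q)$, so $|q-q'|\le2\rho(q)$ at $w+1$ nodes. Apply Lemma 7(1). For equally spaced nodes, take every $\lfloor w/d\rfloor$-th of these nodes. This gives $d+1$ points with gaps at least $w/(dn)$, and Lemma 7(2) applies.

Part 4 is Johnson's argument. Suppose that $L$ polynomials are kept and that index $i$ lies in $n_i$ of their sets $A(q)$. Then

$$(Lt)^2/n\le\sum_in_i^2\le Lt+L(L-1)w,$$

which rearranges to the claim. ∎

### B. Local Analysis

The next lemma shows that one step contracts by the same factor at every radius.

**Lemma 9.** *Let $(j,z,s)$ be regular for $p$, let $0<h\le1$, and let $q$ have degree at most $d$ with $\|q-p\|_{z,h}\le s$. Then the quantities in Algorithm 1 satisfy $G\ne0$ and $\|q-u-p\|_{z,h}\le2^{-d-1}s$.*

*Proof.* Put $E=q-p$. By (4),

$$F=\sum_{i\ge j-1}\binom i{j-1}g_iE^{i-j+1},\qquad G=j\sum_{i\ge j}\binom ijg_iE^{i-j}.$$

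Since $j\binom ij=(i-j+1)\binom i{j-1}$, the term with $i=j$ cancels in $F-GE$:

$$F-GE=g_{j-1}-\sum_{r\ge1}r\binom{j+r}{j-1}g_{j+r}E^{r+1}.$$

All binomial coefficients here are at most $2^\ell\le2^D$, and $\|g_i\|_{z,h}\le2^Dc_i$ by Lemma 6. Condition (5) gives $c_{j-1}\le c_js/K$ and $c_{j+r}s^r\le c_jK^{-r}$. Therefore

$$\|F-GE\|_{z,h}\le4^Dc_js\Big(\frac1K+\sum_{r\ge1}\frac r{K^r}\Big)\le\frac{5\cdot4^Dc_js}K. \tag{6}$$

Next, $|E(z)|\le s$ and $|g_i(z)|\le c_i$. Evaluating $G$ at $z$ gives

$$\|G\|_{z,h}\ge|G(z)|\ge c_j\Big(2^{-4D}-\frac{2^{D+1}}K\Big)\ge2^{-4D-1}c_j. \tag{7}$$

In particular, $G\ne0$.

The polynomials $F-Gu$ and $F-GE$ have degree at most $D$. Since $u$ minimizes $|F-Gu|_{z,h}$, we have $\|F-Gu\|_{z,h}\le\sqrt{D+1}\,\|F-GE\|_{z,h}$. Hence

$$\|G(u-E)\|_{z,h}\le\big(1+\sqrt{D+1}\big)\|F-GE\|_{z,h}.$$

Because $\deg G\le D-d$, Lemma 6(2) together with (6) and (7) yields

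$$\|u-E\|_{z,h}\le\frac{2^D\|G(u-E)\|_{z,h}}{\|G\|_{z,h}}\le\frac{10\big(1+\sqrt{D+1}\big)2^{7D}}K\,s\le2^{-2D}s .$$

The last step uses $10(1+\sqrt{D+1})\le4^D$ for $D\ge3$. Finally, $q-u-p=E-u$ and $2D\ge d+1$. ∎

*Proof of Theorem 1.* We show by induction that $\|q-p\|_{z,h}\le s$ at the beginning of the step with radius $h$. For $h=\varepsilon^2$ this is the hypothesis.

Suppose that it holds for $h$. By Lemma 9, $G\ne0$, and the error before rounding is at most $2^{-d-1}s$. By (3) and $s\ge\varepsilon$, rounding adds at most $(d+1)\varepsilon^2\le2^{-d-1}s$. The new iterate therefore satisfies

$$\|q-p\|_{z,h}\le2^{-d}s. \tag{8}$$

Its Taylor coefficients are bounded by

$$2^d\|p\|+sh^{-d}\le\varepsilon^{-1}+\varepsilon^{-2d-1}\le\varepsilon^{-2d-2},$$

so the start is not abandoned. By Lemma 6(1), inequality (8) gives $\|q-p\|_{z,2h}\le s$, which continues the induction. At $h=1$, the same lemma gives $\|q-p\|\le s$. ∎

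### C. Initialization

The following inequality replaces the identity $Q(x,p(x))=0$ of the noiseless theory. It compares $c_0$ with the other coefficients of the same expansion, and this is what keeps the final error linear in the noise.

**Lemma 10.** *Every $p$ of degree at most $d$ satisfies*

$$c_0\le2^DH\sum_{i\ge1}c_i\,\rho(p)^i.$$

*Proof.* Let $k\in A(p)$ and $e_k=y_k-p(x_k)$, so that $|e_k|\le\rho(p)$. The substitution $y=p(x)+\zeta$ is a polynomial automorphism of the plane, so it preserves multiplicities. The polynomial (4) therefore has multiplicity at least $m$ at $(x_k,e_k)$.

It follows that $\sum_ig_i(x)e_k^i$ has a zero of order at least $m$ at $x_k$. For $a<m$, Lemma 6(1) then gives

$$|g_0^{[a]}(x_k)|=\Big|\sum_{i\ge1}g_i^{[a]}(x_k)e_k^i\Big|\le2^D\sum_{i\ge1}c_i\,\rho(p)^i .$$

Since $\deg g_0<mt$, Lemma 7(3) applies with $I=A(p)$. ∎

**Lemma 11.** *Let $\bar\rho>0$ and $\bar\rho\ge\rho(p)$. There are $j\in\{1,\dots,\ell\}$ and $s\in[\bar\rho,\Lambda_0\bar\rho]$ such that $c_j>0$ and $c_is^i\le K^{-|i-j|}c_js^j$ for all $i$.*

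*Proof.* Put $s_0=2^{D+2}H\bar\rho$ and $\mu=\max_{i\ge1}c_is_0^i$. Lemma 10 gives

$$c_0\le2^DH\mu\sum_{i\ge1}(2^{D+2}H)^{-i}\le\mu/3.$$

Thus $\mu>0$, since otherwise every $g_i$ would vanish and $Q$ would be zero.

Let $J(\sigma)$ be the largest index $i\ge0$ that maximizes $c_i\sigma^i$. This function is nondecreasing in $\sigma$, and $J(s_0)\ge1$. At the $\ell+1$ radii $K^{2k}s_0$, $0\le k\le\ell$, it takes values in $\{1,\dots,\ell\}$. Two consecutive radii, which we write as $s/K$ and $sK$, therefore share a value $j$.

For $i>j$, maximality at $sK$ gives $c_is^i\le K^{j-i}c_js^j$. For $i<j$, maximality at $s/K$ gives $c_is^i\le K^{i-j}c_js^j$. Finally, $s_0\le s\le K^{2\ell}s_0=\Lambda_0\bar\rho$. ∎

*Proof of Theorem 2.* Lemma 7(1) gives $\|p\|\le\kappa(\rho(p)+Y)\le2\kappa Y$. Apply Lemma 11 with $\bar\rho=\max\{\rho(p),\varepsilon\}$. By (3), the resulting $s$ satisfies $\varepsilon\le s\le\Lambda_0Y\le1/\varepsilon$.

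Apply Lemma 7(2) with $k=D$ and $\sigma=1/D$. Since $4e<16$, some $z\in\{0,1/D,\dots,1\}$ satisfies $|g_j(z)|\ge2^{-4D}c_j$. Hence $(j,z,s)$ is regular.

It remains to find $v$. Consider

$$Q_{j-1}(z,p(z)+\zeta)=jg_j(z)\zeta+g_{j-1}(z)+\sum_{r\ge1}\binom{j+r}{j-1}g_{j+r}(z)\zeta^{r+1}.$$

On the circle $|\zeta|=s/2$, the first term has modulus at least $2^{-4D-1}c_js$. By (5), the other terms total at most $2^{D+2}c_js/K$, which is smaller. By Rouché's theorem, $Q_{j-1}(z,\cdot)$ is nonconstant and has a root within $s/2$ of $p(z)$.

Let $v$ be the approximation of this root computed by Algorithm 2. Using (3) once more,

$$\|v-p\|_{z,\varepsilon^2}\le|v-p(z)|+\varepsilon^2\|p\|_{z,1}\le\frac s2+\varepsilon^2+2^{d+1}\kappa Y\varepsilon^2\le\frac s2+\frac\varepsilon2\le s. \qquad ∎$$

### D. Global Guarantees

*Proof of Theorem 3.* We first show that every $p$ is within $3\kappa\Lambda_0\rho(p)$ of an element of $\mathcal C$.

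If $\rho(p)>Y$, then Lemma 7(1) gives $\|p\|\le2\kappa\rho(p)$ and $\|\mathrm{Snap}(0)\|\le\kappa\rho(p)$. The candidate $\mathrm{Snap}(0)$ suffices.

Otherwise put $\bar\rho=\max\{\rho(p),\varepsilon\}$. By Theorems 1 and 2, some last iterate $q$ satisfies $\|q-p\|\le\Lambda_0\bar\rho$. Lemma 8(1) gives $\rho(q)\le2\Lambda_0\bar\rho$, and hence

$$\|\mathrm{Snap}(q)-p\|\le3\kappa\Lambda_0\bar\rho .$$

This is the claim when $\rho(p)\ge\varepsilon$. When $\rho(p)<\varepsilon$, we obtain

$$\|\mathrm{Snap}(q)-\mathrm{Snap}(p)\|\le4\kappa\Lambda_0\varepsilon<\nu.$$

By Lemma 8(2) these two polynomials coincide, so $\|\mathrm{Snap}(q)-p\|\le\kappa\rho(p)$. This proves the claim.

The candidate just found has $\rho$-value at most $4\kappa\Lambda_0\rho(p)$. By Lemma 8(3), the output is $\Lambda$-stable with $\Lambda=11\kappa^2\Lambda_0$. Since $\ell D\le m^2t^2/d$, this has the stated size.

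Lemma 8(4) bounds the length of the list. If $2t>n+d$, any two sets $A(q)$ share more than $d$ indices, so only one polynomial is kept.

For the running time, there are at most $\ell^2(D+1)$ starts, each followed by at most $2B+1$ steps. Rounding and the size test keep every iterate at polynomial bit length. The interpolation, the least-squares problems and Snap are linear systems of polynomial size. Moduli are compared exactly through their squares. ∎

*Proof of Theorem 4.* Any $k$ real nodes with gaps at least $1/k$ satisfy

$$\Phi\le(k^k/k!)^2\le e^{2k}. \tag{9}$$

Suppose first that $\alpha^2n\le8d$. Then $t^2/d\le8n\le64d/\alpha^2$, and part 1 follows from Theorem 3 and (9). The length of the list is at most $nt/(t^2-nd)\le m/\alpha$.

Suppose now that $\alpha^2n>8d$. Split the indices into residue classes modulo $g=\lfloor\alpha^2n/(4d)\rfloor$. Each class has a size $n'$ between $3d/\alpha^2$ and $9d/\alpha^2$, and its nodes have gaps at least $1/n'$.

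Run Algorithm 1 on each class with $t'=\lceil\alpha n'\rceil$. We have $3n'd\le t'^2\le36n'd$. By Theorem 3 and (9), every run has amplification $\exp(O(d/\alpha^2))$.

For each $p$, some class contains at least $t'$ indices of $A(p)$, by averaging. The union of the lists is therefore $\exp(O(d/\alpha^2))$-stable for the full data.

Now apply $\mathrm{Prune}_w$ with $w=\lfloor\alpha^2n/2\rfloor\ge d$. By Lemma 8(3), the amplification grows by a factor $O\big((16e/\alpha^2)^d\big)$. By Lemma 8(4), at most $2/\alpha$ polynomials remain. This proves part 1.

For part 2, let $p_\lambda=\lambda(1+x)^d$ with $\lambda$ real. The first $t$ nodes satisfy $1+x_i\le2\alpha$. Hence

$$\rho(p_\lambda)\le|\lambda|(2\alpha)^d,\qquad p_\lambda(1)=\lambda2^d.$$

Letting $\lambda\to\infty$ in (2) gives $\Lambda\ge\alpha^{-d}$.

For known $\delta$, the values $p_\lambda(1)$ with $\rho(p_\lambda)\le\delta$ fill an interval of length at least $2\delta\alpha^{-d}$. Covering it by $L$ discs of radius $\Lambda\delta$ requires $L\Lambda\ge\alpha^{-d}$. ∎

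*Proof of Theorem 5.* As in [3], put $X_\theta=(1-\theta)X+\theta W$. For real $\theta$, the function $P(\theta)=|\mathrm{Per}\,X_\theta|^2$ is a polynomial of degree at most $d=2N$, and $P(1)=(\mathrm{Per}\,W)^2$.

For $0\le\theta\le1/2$, the relative entropy of $X_\theta$ with respect to $X$ is $O(N^2\theta^2)$. By Pinsker's inequality, their total variation distance is at most $\beta/4$ for all $\theta\le\theta_0$, where $\theta_0=\beta/(C_1N)$ and $C_1$ is an absolute constant.

Take $n=\lceil8d/\beta^2\rceil$ equally spaced nodes and $t=\lceil\beta n/2\rceil$. Then $t^2\ge2nd$, so $m=2$. Query the oracle at $X_{\theta_i}$, where $\theta_i=\theta_0(1+x_i)/2$.

Each answer is $\delta$-accurate with probability at least $3\beta/4$. The fraction of accurate answers lies in $[0,1]$ and has mean at least $3\beta/4$. It is therefore at least $\beta/2$ with probability at least $\beta/4$.

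On this event, $p(x)=P(\theta_0(1+x)/2)$ satisfies $\rho(p)\le\delta$. Theorem 4 returns at most $4/\beta$ polynomials. One of them, $q$, satisfies

$$|q(2/\theta_0-1)-P(1)|\le(2/\theta_0)^d\exp\big(O(d/\beta^2)\big)\,\delta<1/2,$$

provided that $C$ is large enough.

Evaluate every list element at $2/\theta_0-1$ and round its real part to the nearest integer. Repeat the whole procedure $\lceil8/\beta\rceil$ times independently. The probability of missing $P(1)$ is at most $e^{-2}$. Sampling $X$ to polynomially many bits changes the distribution of the queries by an exponentially small amount, so the success probability remains above $2/3$. ∎

## IV. Conclusion

Reed–Solomon codes over $\mathbb R$ and $\mathbb C$ can be list decoded up to the Johnson radius in deterministic polynomial time, even when every sample is perturbed. For equally spaced nodes, a fixed agreement fraction and a fixed gap to that radius, the noise amplification has the optimal exponential order.

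Three questions remain open. The dependence on the agreement fraction lies between $\alpha^{-d}$ and $\exp(O(d/\alpha^2))$, and we do not know which can be reached efficiently. Our analysis does not cover agreement below $\sqrt{nd}$. Finally, the running time has not been optimized and the method has not been tested numerically, so a practical floating-point version is left for future work.
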